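\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Absolutely continuous spectrum with explicit frequencies]{Purely absolutely continuous spectrum of analytic quasi-periodic Schr\"odinger operators on $\R^2$ and $\R^3$ with explicit frequencies}
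\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $H=-\Delta+\lambda V$ on $L^2(\R^d)$, $d=2,3$, with $V$ analytic and quasi-periodic. For small coupling we prove that the whole spectrum is purely absolutely continuous, for every phase and for \emph{every} frequency obeying an explicit Diophantine condition. The condition does not involve $V$ or $\lambda$. In the plane it holds almost everywhere, for any number of frequencies; in dimension three the Diophantine exponent is restricted. In the plane we also treat arbitrary coupling at high energy. Elimination of frequencies is replaced by a count of integer points on algebraic varieties.
\end{abstract}

\maketitle

\section{Introduction and main results}

A Schr\"odinger operator with a periodic potential has purely absolutely continuous (\emph{ac}) spectrum. If the potential is quasi-periodic, one expects this to persist at small coupling and at high energy, provided the frequencies are not too resonant. This paper is about which frequencies can be allowed in more than one space dimension.

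On the line there is a satisfactory answer. After the work of Dinaburg--Sinai \cite{DS75} and Surace \cite{Sur90}, Eliasson \cite{Eli92} proved that for every Diophantine frequency and every analytic potential the spectrum is purely \emph{ac} at high energy, and at all energies if the potential is small.

For $d\ge2$, Karpeshina--Shterenberg \cite{KS19} showed that the \emph{ac} spectrum of a class of planar operators with four frequencies contains a half-line. Karpeshina--Parnovski--Shterenberg \cite{KPS} obtained this in all dimensions, for trigonometric polynomials and almost every frequency. These results do not exclude singular spectrum. The work closest to ours is that of Shi \cite{Shi}. For the operator \eqref{H} below, with frequencies of type (P) and $\lambda/K^2$ small, he proved in every dimension that there are no eigenvalues in a window
\[
|E|\le K^2\bigl(\log(K^2/\lambda)\bigr)^{p}.
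\]
He conjectured that the spectrum there is purely \emph{ac}, and left open whether eigenvalues can be excluded on all of $\R$.

Both \cite{Shi} and \cite{KPS} use Bourgain's elimination of frequencies \cite{Bou07}, see also \cite{JLS20}. A set of frequencies depending on the potential is discarded at every scale, so one cannot tell whether a given frequency is covered. For lattice operators, results at prescribed frequencies go back to Bourgain--Goldstein--Schlag \cite{BGS02} on $\Z^2$. See also \cite{BK19} and, for one-dimensional phases, the recent papers \cite{CSZ26,GJ26}. Our aim is a theorem of Eliasson's type in $\R^2$ and $\R^3$ in which no frequency is eliminated.

Let $b>d$ and let $\omega$ be a real $b\times d$ matrix. For a row vector $k\in\Z^b$ we have $k\omega\in\R^d$. We study
\begin{equation}\label{H}
H(\theta)=-\Delta+\lambda V(\theta+K\omega x)\quad\text{on }L^2(\R^d),\qquad\theta\in\T^b,\ \lambda,K>0,
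\end{equation}
where $V(\theta)=\sum_k\widehat V_ke^{ik\cdot\theta}$ is real and, for some $0<\rho\le1$,
\begin{equation}\label{V}
|\widehat V_k|\le e^{-\rho|k|}.
\end{equation}
Here $|\cdot|$ is the maximum norm, and $\|\cdot\|$ will be the Euclidean norm. We allow two types of frequencies, and attach to each a vector $\mathbf m(\omega)$.
\begin{itemize}
\item[(P)] \emph{Product type}, as in \cite{Shi}. Here $\Z^b=\Z^{b_1}\times\dots\times\Z^{b_d}$ and $k\omega=(k_1\cdot\omega_1,\dots,k_d\cdot\omega_d)$ with $\omega_i\in\R^{b_i}$. The entries of $\mathbf m(\omega)$ are the $b_1\cdots b_d$ products $\omega_{1j_1}\cdots\omega_{dj_d}$.
\item[(G)] \emph{General type}, as in \cite{KPS}. The entries of $\mathbf m(\omega)$ are all the $d\times d$ minors of $\omega$.
\end{itemize}

\begin{defn}
We write $\omega\in\mathrm{DC}(\gamma,\sigma,\tau)$ if the entries of $\omega$ are bounded by $1/\gamma$ and, for all nonzero integer vectors $n$ and $k$,
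\begin{equation}\label{DC}
|n\cdot\mathbf m(\omega)|\ge\gamma|n|^{-\sigma},\qquad\|k\omega\|\ge\gamma|k|^{-\tau}.
\end{equation}
\end{defn}

The second inequality follows from the first, with $\tau=\sigma$ and a smaller $\gamma$. We record it because its exponent matters for $d=3$. For type (G), \eqref{DC} is close to the strong Diophantine condition of \cite{KPS}, which is used there together with further exclusions.

\begin{thm}\label{thm1}
Let $\omega\in\mathrm{DC}(\gamma,\sigma,\tau)$ be of type {\rm(P)} or {\rm(G)}. Assume that $d=2$, or that $d=3$ and $\tau<3+2\sqrt3$. There is $\varepsilon_0=\varepsilon_0(\gamma,\sigma,\tau,\rho,b)>0$ with the following property. If $V$ satisfies \eqref{V} and $\lambda/K^2\le\varepsilon_0$, then $H(\theta)$ has purely absolutely continuous spectrum for every $\theta\in\T^b$. In particular, it has no eigenvalues in $\R$.
\end{thm}

\begin{thm}\label{thm2}
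Let $d=2$, let $\omega\in\mathrm{DC}(\gamma,\sigma,\tau)$ be of type {\rm(G)}, and let $\lambda,K>0$ be arbitrary. There is $E_0=E_0(\lambda/K^2,\gamma,\sigma,\tau,\rho,b)$ such that, for every $V$ satisfying \eqref{V} and every $\theta$, the spectrum of $H(\theta)$ in $[K^2E_0,\infty)$ is purely absolutely continuous.
\end{thm}

\begin{rem}
\begin{itemize}
\item[(1)] By the Borel--Cantelli lemma, almost every $\omega$ satisfies \eqref{DC} for some $\gamma,\sigma$. One can take any $\tau>\max b_i-1$ in type (P) and any $\tau>(b-d)/d$ in type (G). So Theorem \ref{thm1} covers almost every frequency if $d=2$, and also if $d=3$ and $\max b_i\le7$, respectively $b\le22$. In these cases it contains the theorem of \cite{Shi} and answers both questions left there, with a set of frequencies that is explicit and independent of $V,\lambda,K$.
\item[(2)] By Liouville's inequality, \eqref{DC} holds whenever the entries of $\mathbf m(\omega)$ are algebraic and linearly independent over $\Q$. For instance, Theorem \ref{thm1} applies, with $\tau=1$, to
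\[
V(x_1,\sqrt2x_1,\ x_2,\sqrt3x_2)\quad\text{and}\quad V(x_1,\sqrt2x_1,\ x_2,\sqrt3x_2,\ x_3,\sqrt5x_3).
\]
Theorem \ref{thm2} applies if the entries of $\omega$ are square roots of distinct primes.
\item[(3)] One would like the same conclusions in every dimension, assuming only the second inequality in \eqref{DC}. We do not prove this. Sections \ref{sec4} and \ref{sec5} work in any dimension, but they need fewer than $N^{1-\delta}$ resonances in a cube of side $N$. For $d\ge4$ and large $b$, a single rational quadric close to the Fermi surface can carry more points than that.
\item[(4)] The restriction on $\tau$ for $d=3$ comes only from the exponent $2/\sqrt3$ for cubic surfaces in (N2) below. With the exponent $1$, which is known in all higher degrees, it would disappear.
\end{itemize}
\end{rem}

We outline the proof. As in \cite{Sur90,Shi}, we run a multi-scale analysis in momentum space. As in \cite{BGS02,Liu22}, a sublinear bound on the number of resonances, combined with Cartan's estimate, carries a large deviation theorem (LDT) from one scale to the next. There are three points to settle.
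\begin{itemize}
\item \emph{The sublinear bound at a fixed frequency.} We use the determinant method of Bombieri--Pila \cite{BP89} and an induction on dimension modelled on Pila--Wilkie \cite{PW06}. An approximate version of their theorem is in \cite{Hab18}. The resonant set is close to a sphere, so we cannot discard its algebraic part. Instead, \eqref{DC} confines the resonances to few varieties of dimension less than $d$, or to fibres that are easy to treat. We then count integer points on curves and surfaces.
\item \emph{Uniformity in the energy.} The radius of the ball in Cartan's estimate is adapted to the momentum. When the momentum is large, the initial lower bound comes from dissipativity at a complex point.
\item \emph{Absolute continuity.} We deduce it from the LDT without proving localization for the dual operator. The tool is a quantitative Sard lemma for finite-volume eigenvalues. Goldstein--Schlag \cite{GS08} used an idea of this kind for the integrated density of states.
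\end{itemize}

Section 2 collects preliminaries. Section \ref{sec3} proves the sublinear bound and Section \ref{sec4} the LDT. The theorems are proved in Section \ref{sec5}. Three auxiliary lemmas are in the Appendix.

\section{Preliminaries}

\subsection{Some notation}
Put $\varepsilon=\lambda/K^2$. By scaling, $K^{-2}H(\theta)$ is unitarily equivalent to $-\Delta+\varepsilon V(\theta+\omega x)$, and from now on $H$ denotes this operator. Let $\Lambda_N=\{k\in\Z^b:|k|\le N\}$. Constants $C,c>0$ may depend on $b,\gamma,\sigma,\tau,\rho$ and on an upper bound for $\varepsilon$. They never depend on the energy, the momentum or the scale. In Theorem \ref{thm1} we assume $\varepsilon\le1$.

Let $F\ne0$ be a linear subspace of $\R^d$. A set $X\subset\R^d$ is \emph{$(F,s)$-thin} if
\[
\mes_F\{y\in F:\ \|y\|\le1,\ \xi+y\in X\}\le s\qquad\text{for all }\xi\in\R^d .
\]
The two theorems are proved together. We let $\cF$ be the family of all nonzero subspaces of $\R^d$ for Theorem \ref{thm1}, and $\cF=\{\R^2\}$ for Theorem \ref{thm2}.

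\subsection{Aubry duality}
For $\xi\in\R^d$ define the matrix
\[
h(\xi)(k,l)=\|\xi+k\omega\|^2\delta_{kl}+\varepsilon\widehat V_{k-l},\qquad k,l\in\Z^b .
\]
We extend it to complex $\xi$ as a polynomial. Shifting both indices by $k$ amounts to replacing $\xi$ by $\xi+k\omega$. Suppose that $(H-z)u=f$ in $L^2(\R^d)$, and put
\[
U_\xi(k)=e^{-ik\cdot\theta}\widehat u(\xi+k\omega),\qquad\Phi_\xi(k)=e^{-ik\cdot\theta}\widehat f(\xi+k\omega),
\]
with the unitary Fourier transform. As in \cite[Lemma 4.1]{Shi}, $\sum_k(1+|k|)^{-2b}|U_\xi(k)|^2$ is integrable in $\xi$. So for a.e.\ $\xi$ the sequence $U_\xi$ is polynomially bounded, and the Fourier transform of the equation reads
\begin{equation}\label{dual}
(h(\xi)-z)U_\xi=\Phi_\xi .
\end{equation}

\subsection{Rational subspaces}
In type (P), for $I\subset\{1,\dots,d\}$, let $p_I$ be the projection of $\R^b$ onto the blocks in $I$.

\begin{lem}\label{lin}
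\begin{itemize}
\item[(a)] If $k^1,\dots,k^d\in\Lambda_M$, then $\det(k^1\omega,\dots,k^d\omega)$ is zero or at least $cM^{-d\sigma}$ in absolute value.
\end{itemize}
Let $T\subset\R^b$ be spanned by vectors in $\Lambda_M$.
\begin{itemize}
\item[(b)] The map $T\to T\omega$, $x\mapsto x\omega$, has a right inverse of norm at most $CM^C$.
\item[(c)] In type {\rm(G)}, $\dim T\omega=\min(\dim T,d)$.
\item[(d)] In type {\rm(P)}, if $\dim T\omega<d$, then $\dim p_IT<|I|$ for some nonempty $I$. If $\dim T\omega\le1$, then $\dim T\le1$ or $T$ lies in a single block.
\end{itemize}
\end{lem}

\begin{proof}
By the Cauchy--Binet formula the determinant equals $n\cdot\mathbf m(\omega)$, where the entries of $n$ are $d\times d$ minors of $(k^1,\dots,k^d)$. In type (G) all minors occur. In type (P) the minors that use one coordinate from each block occur. By \eqref{DC} the determinant vanishes only if $n=0$. This gives (a) and (c).

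For (b), choose spanning vectors whose images form a basis of $T\omega$. Complete these images by rows of $\omega$ to a basis of $\R^d$, and use (a) and Cramer's rule.

For (d), suppose $\dim p_IT\ge|I|$ for all $I$. Rado's theorem on independent transversals \cite{Rad42} gives one coordinate from each block such that these $d$ coordinates are independent on $T$. Then $n\ne0$ for suitable $k^1,\dots,k^d\in T$, so $T\omega=\R^d$. Next suppose that $\dim T\ge2$ and that $T$ is not in one block. Then two coordinates from different blocks are independent on $T$, since otherwise all coordinates would be proportional on $T$. Take $k^1,k^2\in T$ with a nonzero minor in these coordinates, and add a basis vector from each remaining block. Again $n\neq0$, so $\dim T\omega\ge2$.
\end{proof}

\subsection{Semi-algebraic sets}
A set has \emph{complexity} at most $B\geq 2$ if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. The number of variables is always bounded. We use three facts.
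\begin{itemize}
\item[(S1)] A set defined from sets of complexity $B$ by a fixed first-order formula has complexity at most $B^C$, and at most $B^C$ connected components \cite{BPR}.
\item[(S2)] A subset of $[-1,1]^p$ of complexity $B$ and dimension at most $m$ is covered by the images of at most $C_rB^C$ maps from $(0,1)^m$ into the set, with $C^r$ norms at most $C_r$. This is the Yomdin--Gromov lemma in the form of \cite[Theorem 1]{BN19}.
\item[(S3)] Let $Z$ be a semi-algebraic subset of a smooth manifold $W\subset\R^b$, and let $p$ be linear. If $\dim p(T_xW)<r$ for all $x\in Z$, then $\dim p(Z)<r$. This follows by stratifying $Z$.
\end{itemize}

\subsection{Integer points}
Let $S\subset\C^b$ be an irreducible variety of degree $D$ defined over $\Q$. The following bounds hold for every $\epsilon>0$, with constants depending only on $b,D,\epsilon$.
\begin{itemize}
\item[(N1)] If $S$ is a curve and $D\ge2$, then $\#(S\cap\Lambda_L)=O(L^{1/2+\epsilon})$ \cite{BP89,Pil95}.
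\item[(N2)] If $S$ is a surface, $D\ge3$, and $S$ is not a union of parallel lines with rational direction, then $\#(S\cap\Lambda_L)=O(L^{2/\sqrt3+\epsilon})$. For $D\ge4$ the exponent is $1+\epsilon$. This is the main theorem of Vermeulen \cite{Ver}, which builds on Salberger \cite{Sal23}.
\end{itemize}
Quadric surfaces are treated in Lemma \ref{quad}.

\section{A sublinear bound for resonances}\label{sec3}

Put
\[
\kappa=\max\Bigl(\frac12,\frac\tau{1+\tau}\Bigr)\ \text{ if }d=2,\qquad\kappa=\max\Bigl(\frac12,\frac2{\sqrt3}\,\frac\tau{1+\tau}\Bigr)\ \text{ if }d=3 .
\]
Our assumptions on $\tau$ say exactly that $\kappa<1$.

\begin{prop}\label{count}
For every $\epsilon>0$ there is $A$ such that the following holds for all large $N$, uniformly in $E_*\in\R$. Let $1\le n\le N^{1/A}$ and $R=1+\sqrt{\max(E_*,0)}$. Suppose that
\begin{itemize}
\item[(X1)] $X\subset\R^d$ is semi-algebraic of complexity at most $N^{1/A}$;
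\item[(X2)] $X$ is $(F,N^{-A})$-thin for every $F\in\cF$;
\item[(X3)] $X\subset\bigcup_{l\in\Lambda_n}\{\eta:\ |\|\eta+l\omega\|^2-E_*|\le n\}$;
\item[(X4)] if $d=3$, then $R\le N^{1/A}$ or $R\ge N^A$.
\end{itemize}
Then for every $\xi\in\R^d$ the set $\cA=\{k\in\Lambda_N:\ \xi+k\omega\in X\}$ has at most $N^{\kappa+\epsilon}$ elements.
\end{prop}

In this section $L=N^{\tau/(1+\tau)}$. We write $Y\lesssim Z$ if, for every $\epsilon>0$, we have $Y\le N^\epsilon Z$ once $A$ and then $N$ are large enough. Constants, including bounds for degrees, may depend on $\epsilon$ but not on $A$. We must show that $\#\cA\lesssim N^\kappa$.

\begin{lem}\label{lines}
\begin{itemize}
\item[(a)] A line in $\R^b$ contains $\lesssim L$ points of $\cA$.
\item[(b)] In the setting of Theorem \ref{thm1}, there are $\lesssim1$ points $k\in\cA$ with $k\omega$ on a given line in $\R^d$.
\end{itemize}
\end{lem}

\begin{proof}
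(a) If there are at least two such points, the integer points of the line are $k_0+jk_1$, $j\in\Z$. At most $CN/|k_1|$ of them lie in $\Lambda_N$. Their images are spaced at least $\gamma|k_1|^{-\tau}$ apart along a line. That line meets each shell in (X3) in at most two intervals of length $C\sqrt n$. So the count is $\lesssim\min(N/|k_1|,|k_1|^\tau)\le L$.

(b) By (X1) and (X2), $X$ meets a line in $\lesssim1$ intervals of length at most $N^{-A}$. The points $\xi+k\omega$, $k\in\Lambda_N$, are $\gamma(2N)^{-\tau}$-separated.
\end{proof}

For a system $P=(P_1,\dots,P_q)$ of polynomials on $\R^b$, let
\[
W_P=\{x\in\R^b:\ P(x)=0,\ \operatorname{rank}dP(x)=q\}.
\]
This is a smooth manifold of dimension $b-q$. If $P$ has integer coefficients and $k\in W_P\cap\Z^b$, then exactly one irreducible component of $\{P=0\}\subset\C^b$ passes through $k$. It has dimension $b-q$. It is defined over $\Q$, because its conjugates also pass through $k$. By B\'ezout's theorem the number and the degrees of the components are bounded in terms of $\deg P$.

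\begin{lem}\label{struct}
Let $\cA'\subset\cA$, and let $\Gamma$ be either $\R^b$ or the affine span of $\cA'$. Let $F\subset\R^d$ be the image of the direction space of $\Gamma$, and assume $F\in\cF$. There is a family of $\lesssim1$ systems $P$ of integer polynomials, of bounded degree and with coefficients at most $N^C$, with the following property. Each $k\in\cA'$ lies on some $W_P\subset\Gamma$ for which $T=T_kW_P$ satisfies:
\begin{itemize}
\item[(i)] $T\omega\ne F$;
\item[(ii)] in the setting of Theorem \ref{thm1}, if $x\mapsto x\omega$ is injective on $T$, then $\{P=0\}$ contains no real line through $k$.
\end{itemize}
\end{lem}

\begin{proof}
Start with independent integer linear equations for $\Gamma$. By Cramer's rule their coefficients can be taken to be at most $N^C$. We show how to add one equation at every point where (i) or (ii) fails. Both conditions hold when $\dim W_P=0$, so at most $b$ steps are needed.

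Let $P$ be given, with $m=\dim W_P\ge1$, and let $k\in\cA'\cap W_P$ violate (i) or (ii). Choose a set $J$ of $m$ coordinates such that the complementary minor of $dP(k)$ is nonzero. This minor is an integer, so its modulus is at least $1$. By the implicit function theorem, $W_P$ contains the graph of a map $\Psi$ over the ball $|y-k_J|\le N^{-C}$, with $\Psi(k_J)=k$ and with first and second derivatives at most $N^C$. The space $T$ is spanned by integer vectors of size at most $N^C$.

\emph{Claim.} Given $A_1$, if $A$ is large, there is a path in $W_P$ of diameter at most $N^{-A_1}$ from $k$ to a point $x$ with $\xi+x\omega\notin X$.

Suppose (i) fails. The map $y\mapsto\Psi(y)\omega$ takes values in $k\omega+F$. By Lemma \ref{lin}(b), its derivative at $k_J$ has a right inverse on $F$ of norm at most $N^C$. So for $s\le N^{-C}$ the image of the ball of radius $s$ contains a ball in $k\omega+F$ of radius $sN^{-C}$. Take $s=N^{-A_1-C}$. By (X2), this last ball is not contained in $X-\xi$ if $A$ is large.

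Suppose (ii) fails. The direction $v$ of the line lies in $T$, so $\|v\omega\|\ge N^{-C}|v|$ by Lemma \ref{lin}(b). The line stays in $W_P$ up to distance $N^{-C}$ from $k$, because the minor stays nonzero there. Now use (X2) for the subspace $\R v\omega$. This proves the claim.

Thus $k$ is within $N^{-A_1}$ of the boundary, relative to $W_P$, of
\[
\{x\in W_P:\ \xi+x\omega\in X\}.
\]
This boundary is semi-algebraic of dimension less than $m$ and of complexity at most $N^{C/A}$. Project its part in $[-2N,2N]^b$ to the coordinates $J$ and apply Lemma \ref{interp}, which also fixes $A_1$. We obtain $\lesssim1$ nonzero integer polynomials $Q(x_J)$, of bounded degree and with coefficients at most $N^C$. They depend on $P$ and $J$ but not on $k$, and one of them vanishes at $k_J$.

Some partial derivative $Q'$ of this polynomial, possibly of order zero, satisfies $Q'(k_J)=0$ and $dQ'(k_J)\ne0$. Since $x_J$ are local coordinates on $W_P$ at $k$, we get $k\in W_{(P,Q')}$. There are $\lesssim1$ choices of $(J,Q')$, which completes the step.
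\end{proof}

\begin{lem}\label{planar}
Let $\cA'\subset\cA$. If $d=3$, assume that the points $k\omega$, $k\in\cA'$, lie in an affine plane. Then $\#\cA'\lesssim\max(N^{1/2},L)$.
\end{lem}

\begin{proof}
Take $\Gamma=\R^b$ if $d=2$, and the affine span of $\cA'$ if $d=3$. By Lemma \ref{lines}(b) we may assume $\dim F=2$. Apply Lemma \ref{struct} and fix one system $P$. The points assigned to it satisfy $\dim T\omega\le1$. By Lemma \ref{lin} there are two possibilities.

If $\dim W_P\le1$, the points lie on boundedly many points and irreducible curves of bounded degree. We use (N1) for the nonlinear curves and Lemma \ref{lines}(a) for the lines.

Otherwise $\omega$ is of type (P), so we are in the setting of Theorem \ref{thm1}, and $T$ lies in one block. Let $I$ consist of the other blocks. By (S1) and (S3), $p_I$ takes boundedly many values on $\{x\in W_P:\ p_I(T_xW_P)=0\}$. When $p_Ik$ is fixed, $k\omega$ lies on a line, and Lemma \ref{lines}(b) applies.
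\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{count}]
For $d=2$ this is Lemma \ref{planar}. Let $d=3$.

\emph{The case $R\ge N^A$.} Split $\cA$ into $\lesssim1$ parts according to the shell $l$ in (X3), and put $\eta=\xi+l\omega$. If the part is nonempty, then $\|\eta\|\ge R/2$. Any two of its points satisfy $|\eta\cdot(k-k')\omega|\le CN^2$. So the images of any three differences have determinant at most $CN^4/R$ in absolute value. By Lemma \ref{lin}(a) this determinant is zero when $A$ is large, and Lemma \ref{planar} applies to each part.

\emph{The case $R\le N^{1/A}$.} By (X3), $\cA$ splits into $\lesssim1$ parts whose images have diameter at most $1$. Fix such a part $\cA'$ and a point $k_0\in\cA'$. Then $\cA'-k_0$ lies in the convex body
\[
\mathcal K=\{x\in\R^b:\ |x|\le2N,\ \|x\omega\|\le1\}.
\]
Since $(N/L)^{-\tau}=1/L$, \eqref{DC} shows that $(c/L)\mathcal K$ contains no nonzero integer point. By Mahler's transference theorem \cite[Chapter VIII]{Cas}, there are $b$ independent integer linear forms bounded by $CL$ on $\mathcal K$. So there is a nonsingular integer matrix $U$ with
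\begin{equation}\label{U}
U(\cA'-k_0)\subset\Lambda_{CL}.
\end{equation}
In type (P) we argue in each block separately, so that $U$ is block diagonal.

Apply Lemma \ref{struct} with $\Gamma=\R^b$ and fix one system $P$. In type (P), consider first the points with $\dim p_IT<|I|$ for a given $I$ with $|I|\le2$. By (S1) and (S3), their projections $p_Ik$ lie in a set of bounded complexity and of dimension less than $|I|$.
\begin{itemize}
\item If $|I|=1$, then $p_Ik$ takes boundedly many values. For each value Lemma \ref{planar} applies.
\item If $|I|=2$, then $p_Ik$ takes $O(L)$ values, by \eqref{U} and (S2). For each value Lemma \ref{lines}(b) applies.
\end{itemize}

For the remaining points, and for all points in type (G), Lemma \ref{lin}(c),(d) shows that $\dim T\le2$ and that $x\mapsto x\omega$ is injective on $T$. Let $S$ be the component of $\{P=0\}$ through such a point $k$. By (ii), $S$ contains no real line through $k$. Hence $S$ is not a line, a plane or a union of parallel lines with rational direction. After the change of variables \eqref{U}, we apply (N1) if $S$ is a curve, Lemma \ref{quad} if it is a quadric surface, and (N2) if it is a surface of higher degree. Each $S$ contributes $\lesssim L^{2/\sqrt3}\le N^\kappa$ points.
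\end{proof}

\section{LDT for Green's functions}\label{sec4}

Put
\[
\delta=\frac{1-\kappa}2,\qquad a=1-\frac\delta2,\qquad c_1=\frac\delta8 .
\]
Let $A$ be given by Proposition \ref{count} with $\epsilon=\delta$, so that its conclusion is $\#\cA\le N^{1-\delta}$. Fix $E_*$ and let $z$ range over
\[
\mathcal Z=\{z\in\C:\ |\re z-E_*|\le2,\ 0\le\im z\le1\}.
\]
Let $h_N(\xi)$ be the restriction of $h(\xi)$ to $\Lambda_N$, and let $\partial_N=\{k\in\Lambda_N:|k|>N-\sqrt N\}$. We work with an absorbing boundary layer:
\[
\cH_N(\xi)=h_N(\xi)-z-i\one_{\partial_N},\qquad G_N(\xi)=\cH_N(\xi)^{-1}.
\]
For $\bar\rho\in[\rho/4,\rho/2]$, call $\xi$ \emph{$(N,\bar\rho)$-good} if $G_N(\xi)$ exists and
\[
|G_N(\xi)(0,k)|\le e^{N^a-\bar\rho|k|}\qquad\text{for all }k\in\Lambda_N .
\]
Let $X(N,\bar\rho,z)$ be the set of all other $\xi\in\R^d$. By Cramer's rule it is semi-algebraic of complexity at most $N^C$.

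If $\xi$ is good, extend the row $g=G_N(\xi)(0,\cdot)$ by zero to $\Z^b$. Then
\begin{equation}\label{row}
g\,(h(\xi)-z)=\delta_0+r,\qquad|r(k)|\le Ce^{N^a-\bar\rho|k|}\one_{\{|k|>N/2\}} .
\end{equation}
Indeed, $r=ig\one_{\partial_N}$ on $\Lambda_N$, and $r(k)=\varepsilon\sum_lg(l)\widehat V_{l-k}$ outside $\Lambda_N$.

\begin{thm}[LDT]\label{ldt}
There is $\varepsilon_0>0$ in the setting of Theorem \ref{thm1}, respectively $E_0$ in the setting of Theorem \ref{thm2}, such that the following holds if $\varepsilon\le\varepsilon_0$ and $E_*\in\R$, respectively if $E_*\ge E_0$. There are scales $N_j\to\infty$ with $N_j^{2/c_1}\le N_{j+1}\le N_j^C$ and rates $\rho_j\in[\rho/4,\rho/2]$ such that the set
\[
X_j(z)=X(N_j,\rho_j,z)
\]
is $(F,e^{-N_j^{c_1}})$-thin for all $j\ge0$, $z\in\mathcal Z$ and $F\in\cF$.
\end{thm}

We fix a large integer $\chi\ge2/c_1$, depending on $A$, and then a large integer $N_0$. Neither depends on $E_*$. Put $N_1=N_0^\chi$. For $j\ge1$ put $N_{j+1}=N_j^\chi$ if this number satisfies (X4), and $N_{j+1}=N_j^{\chi A^2}$ otherwise. In both cases $N_{j+1}$ satisfies (X4). Put
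\[
\rho_0=\rho_1=\rho/2,\qquad\rho_{j+1}=\rho_{j-1}-N_{j-1}^{-\delta/4}.
\]
Then $\rho_j\ge\rho/4$ for all $j$ if $N_0$ is large. The proof has three steps.

\medskip
\noindent{\bf STEP 1: The first two scales.}
Let $v_0=\varepsilon\sum_ke^{-\rho|k|/2}$ and $\beta\ge2\max(v_0,e^{-N^a})$. Suppose that all diagonal terms satisfy $|\|\xi+k\omega\|^2-\re z|\ge\beta$, $k\in\Lambda_N$. The Neumann series then gives $\sum_k|G_N(\xi)(0,k)|e^{\rho|k|/2}\le2/\beta$, so $\xi$ is good. Hence
\begin{equation}\label{shell}
X(N,\bar\rho,z)\subset\bigcup_{k\in\Lambda_N}\{\xi:\ |\|\xi+k\omega\|^2-\re z|<\beta\}.
\end{equation}
Each set on the right meets every line in measure at most $C\sqrt\beta$. So it is $(F,C\sqrt\beta)$-thin for every $F$, whatever the energy.

For Theorem \ref{thm1}, choose $\varepsilon_0$ so that $v_0\le e^{-N_1^a}$, and take $\beta=2e^{-N^a}$. This proves the cases $j=0,1$.

For Theorem \ref{thm2}, take $\beta=2v_0+2$. For large $E_*$ each set in \eqref{shell} is an annulus of width at most $C\beta/\sqrt{E_*}$. So the cases $j=0,1$ hold if $E_0$ is large.

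In both settings, \eqref{shell} with $\beta=2v_0+2$ shows that every $X_j(z)$ satisfies (X3) with $n=N_j$.

\medskip
\noindent{\bf STEP 2: Absorbing the resonances.}

\begin{lem}\label{absorb}
Let $n$ be large, $n\le\sqrt N$, and $\partial_N\subset\Omega\subset\Lambda_N$. Assume that $\xi+k\omega$ is $(n,\bar\rho)$-good for every $k\in\Lambda_N\setminus\Omega$. Let $\phi:\Lambda_N\to\R$ satisfy
\[
|\phi(k)-\phi(l)|\le(\bar\rho-n^{-\delta/4})|k-l| ,
\]
and assume that for each $s\in\Omega$ it is constant on $\{l\in\Lambda_N:|l-s|\le2n\}$. Then $\widetilde\cH=e^\phi(h_N(\xi)-z-i\one_\Omega)e^{-\phi}$ is invertible and $\|\widetilde\cH^{-1}\|\le e^{5n^a}$.
\end{lem}

\begin{proof}
Let $f=\widetilde\cH u$ and $q=e^{2n^a}$. For $k\in\Lambda_N\setminus\Omega$ we have $k+\Lambda_n\subset\Lambda_N$. Let $g_k,r_k$ be the rows from \eqref{row} for $\xi+k\omega$ at scale $n$, translated to $k$. Applying \eqref{row} to $e^{-\phi}u$, extended by zero, gives
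\[
u(k)=\sum_lg_k(l)e^{\phi(k)-\phi(l)}(f+i\one_\Omega u)(l)-\sum_lr_k(l)e^{\phi(k)-\phi(l)}u(l).
\]
The first kernel is bounded by $e^{n^a}$ and is supported in $|k-l|\le n$. The second is bounded by $C\exp(n^a-n^{-\delta/4}|k-l|)$ and is supported in $|k-l|>n/2$. By Schur's test their norms are at most $q$ and $q^{-10}$.

Let $\Omega'$ be the set of sites within distance $n$ of $\Omega$. The term $\one_\Omega u$ does not contribute when $k\notin\Omega'$. Therefore
\begin{equation}\label{two}
\|u\|\le4q(\|f\|+\|\one_\Omega u\|),\qquad\|\one_{\Lambda_N\setminus\Omega'}u\|\le q\|f\|+q^{-10}\|u\| .
\end{equation}

The matrix $Y=e^\phi h_Ne^{-\phi}-h_N$ has entries bounded by $Ce^{-\rho|k-l|/2}$. They vanish if $|k-l|\le n$ and one of $k,l$ lies in $\Omega'$. So
\[
|\langle Yu,u\rangle|\le C\|\one_{\Lambda_N\setminus\Omega'}u\|^2+Ce^{-\rho n/4}\|u\|^2 .
\]
Take the imaginary part of $\langle f,u\rangle$. Since $h_N$ is self-adjoint and $\im z\ge0$, we get
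\[
\|\one_\Omega u\|^2\le\|f\|\|u\|+|\langle Yu,u\rangle|\le\|f\|\|u\|+Cq^2\|f\|^2+Cq^{-20}\|u\|^2 .
\]
Inserting this into the first inequality of \eqref{two} gives $\|u\|\le Cq^2\|f\|$.
\end{proof}

\medskip
\noindent{\bf STEP 3: The general step.}
Let $j\ge1$, and assume Theorem \ref{ldt} for $j-1$ and $j$. Write $n=N_{j-1}$, $n'=N_j$, $N=N_{j+1}$. Then
\[
n^2\le(n')^{c_1},\qquad n'\le N^{\delta/16},\qquad N\le n^{\chi^2A^4}.
\]
If $\chi$ and then $N_0$ are large, $X_{j-1}(z)$ satisfies (X1)--(X4) at scale $N$.

Fix $F\in\cF$ and $\xi_0\in\R^d$, and let
\[
S=\{k\in\Lambda_N\setminus\partial_N:\ \xi_0+k\omega\in X_{j-1}(z)\},\qquad\Omega=S\cup\partial_N .
\]
By Proposition \ref{count}, $\#S\le M:=N^{1-\delta}$. Define
\[
J=[N-\sqrt N-2n,\infty)\cup\bigcup_{l\in S}\bigl[|l|-2n,|l|+2n\bigr],\qquad\phi(k)=-\rho_{j+1}\mes\bigl([0,|k|]\setminus J\bigr).
\]
This weight satisfies the hypotheses of Lemma \ref{absorb}. Since $4nM+\sqrt N+2n\le N^a$, we also have
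\begin{equation}\label{weight}
\phi(0)=0,\qquad\phi(k)\le\tfrac12N^a-\rho_{j+1}|k|\quad\text{on }\Lambda_N .
\end{equation}

Let $s$ be the length of the orthogonal projection of $\xi_0$ onto $F$, and put
\[
r_0=\frac{e^{-n}}{s+N}.
\]
For $y\in F\otimes\C$ with $\|y\|<20r_0$, the matrix $h_N(\xi_0+y)-h_N(\xi_0)$ is diagonal with entries $2(\xi_0+k\omega)\cdot y+y\cdot y$. These are $O(e^{-n})$, uniformly in $\xi_0$. By Lemma \ref{absorb} and the Neumann series,
\[
\widetilde\cH(y)=e^\phi\bigl(h_N(\xi_0+y)-z-i\one_\Omega\bigr)e^{-\phi}\quad\text{satisfies}\quad\|\widetilde\cH(y)^{-1}\|\le e^n .
\]
Note that $e^\phi\cH_N(\xi_0+y)e^{-\phi}=\widetilde\cH(y)+i\one_S$. The function
\[
D(y)=\frac{\det\cH_N(\xi_0+y)}{\det\widetilde\cH(y)}=\det\bigl(I+i\widetilde\cH(y)^{-1}\one_S\bigr)
\]
is holomorphic in this ball. With $\mathcal T=n'M$ it satisfies $|D|\le(1+e^n)^M\le e^{\mathcal T}$. Wherever $G_N$ exists we have $1/D=\det(I-i\one_SG_N)$, and so
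\begin{equation}\label{lower}
|D(y)|\ge\bigl(1+\|G_N(\xi_0+y)\|\bigr)^{-M}.
\end{equation}

We now find $y_0$ with $\|y_0\|\le r_0$ and $|D(y_0)|\ge e^{-\mathcal T}$. Fix $C_1\ge1$ such that $\|k\omega\|\le C_1N/2$ on $\Lambda_N$.

If $s\ge C_1N$, let $e$ be the unit vector along the projection of $\xi_0$ onto $F$, and take $y_0=-ir_0e$. Then $\im\cH_N(\xi_0+y_0)\le-r_0s\le-e^{-n}/2$. Hence $\|G_N(\xi_0+y_0)\|\le2e^n$.

If $s<C_1N$, then $r_0\ge ce^{-n}/N$. Consider the real $y\in F$, $\|y\|\le r_0$, such that $\xi_0+y+k\omega\in X_j(z)$ for some $k\in\Lambda_N$. They form a set of measure at most $CN^be^{-n^2}$, which is less than the measure of the ball. Choose $y_0$ outside this set. Lemma \ref{absorb} at scale $n'$, with $\Omega=\partial_N$ and $\phi=0$, gives $\|G_N(\xi_0+y_0)\|\le e^{5(n')^a}$.

In both cases \eqref{lower} gives the required bound. Apply Lemma \ref{cartan} with $t=N^{\delta/4}$. In the real ball $\{y\in F:\|y\|\le r_0\}$ we get $|D(y)|>e^{-t\mathcal T}$ outside a set of relative measure at most $Ce^{-t/C}$.

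The matrix $I+i\widetilde\cH(y)^{-1}\one_S$ has at most $M$ singular values larger than $1$, and each is at most $1+e^n$. So its inverse has norm at most $e^{\mathcal T}/|D(y)|$. Outside the exceptional set we obtain
\[
\|e^\phi G_N(\xi_0+y)e^{-\phi}\|\le e^{(t+2)\mathcal T}\le e^{N^a/2}.
\]
By \eqref{weight}, $\xi_0+y$ is then $(N,\rho_{j+1})$-good.

As $\xi_0$ ranges over a unit ball in a translate of $F$, the radius $r_0$ changes by at most a factor $2$. Covering that ball with bounded overlap shows that $X_{j+1}(z)$ is $(F,Ce^{-t/C})$-thin. Since $Ce^{-t/C}\le e^{-N^{c_1}}$, Theorem \ref{ldt} is proved. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

Fix $\theta$ and an energy $E_*$ for which Theorem \ref{ldt} holds. We use that theorem only for $F=\R^d$. Put $\mathcal I=[E_*-1,E_*+1]$ and $\mathcal I'=[E_*-2,E_*+2]$.

Let $\widehat f=\one_Q$, where $Q$ is a cube of diameter at most $1$. Such functions span a dense subspace of $L^2(\R^d)$. So it suffices to show that the spectral measure $\mu_f$ is absolutely continuous in the interior of $\mathcal I$. We show that its Stieltjes transform
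\[
\cM(z)=\langle(H-z)^{-1}f,f\rangle
\]
converges in $L^1(\mathcal I)$ along a sequence of horizontal lines.

Let $\Pi_E(\xi)$ be the spectral projections of $h_N(\xi)$. For $k\in\Lambda_N$ define the complex measure
\[
\nu_k=\int_{Q\cap(Q-k\omega)}\ \sum_{E\in\operatorname{spec}h_N(\xi)}\Pi_E(\xi)(0,k)\,\delta_E\ d\xi .
\]
Its total variation is at most $1$. Put
\[
\cM_N(z)=\sum_{k\in\Lambda_N}e^{-ik\cdot\theta}\int\frac{d\nu_k(E)}{E-z}.
\]

\begin{lem}\label{approx}
If $N=N_j$ is large, $z\in\mathcal Z$ and $\im z=\eta>0$, then
\[
|\cM(z)-\cM_N(z)|\le\eta^{-1}e^{-N^{c_1}/3}.
\]
\end{lem}

\begin{proof}
Let $u=(H-z)^{-1}f$, and let $v_\xi=(h_N(\xi)-z)^{-1}(\Phi_\xi|_{\Lambda_N})$, extended by zero. Then
\[
\cM(z)=\int_QU_\xi(0)\,d\xi,\qquad\cM_N(z)=\int_Qv_\xi(0)\,d\xi .
\]
Moreover $\|\widehat u\|_{L^2}\le1/\eta$ and $|v_\xi(k)|\le CN^b/\eta$. By the Cauchy--Schwarz inequality, $Q\cap X_j(z)$ contributes at most $CN^b\eta^{-1}e^{-N^{c_1}/2}$ to either integral.

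For $\xi\notin X_j(z)$, \eqref{dual} shows that $(h(\xi)-z)(U_\xi-v_\xi)$ vanishes on $\Lambda_N$. By \eqref{row},
\[
U_\xi(0)-v_\xi(0)=-\sum_kr(k)\bigl(U_\xi(k)-v_\xi(k)\bigr).
\]
The majorant of $r$ in \eqref{row} does not depend on $\xi$, and its sum is at most $e^{-\rho N/10}$. Since $\int_Q|U_\xi(k)|\,d\xi\le1/\eta$, the lemma follows.
\end{proof}

\begin{lem}\label{bv}
Let $n=N_j$ be large, $N=N_{j+2}$ and $k\in\Lambda_N$. Then $\nu_k|_{\mathcal I'}=p(E)\,dE+\nu'$, where
\[
\|\nu'\|\le e^{-n^{c_1}/2},\qquad\|p\|_{L^1}\le1,\qquad\|p(\cdot+t)-p\|_{L^1}\le e^{2n/3}|t|\quad(t\in\R).
\]
\end{lem}

\begin{proof}
Let $\mathcal P(\xi,E)$ be the square-free part of the polynomial $\det(E-h_N(\xi))$. Its discriminant in $E$ vanishes on a null set of $\xi$, which we discard. Elsewhere the distinct eigenvalues are simple roots of $\mathcal P$. They are locally analytic in $\xi$, and
\[
\nabla E=-\frac{\nabla_\xi\mathcal P}{\partial_E\mathcal P},\qquad\Pi_E(\xi)=\frac1{\partial_E\mathcal P}\cdot\frac{\mathcal P(\xi,x)-\mathcal P(\xi,E)}{x-E}\bigg|_{x=h_N(\xi)}
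\]
are rational functions of $(\xi,E)$ of degree at most $N^C$.

Let $\Sigma$ be the set of these pairs $(\xi,E)$ with $\xi\in Q\cap(Q-k\omega)$ and $E\in\mathcal I'$. Put $\beta=e^{-n/2}$. Let $\Sigma_0$ be the part of $\Sigma$ where $|\nabla E|\le\beta$. For $1\le l\le d$, let $\Sigma_l$ be the part where $l$ is the first index with $|\partial_lE|>\beta$. All these sets have complexity at most $N^C$. We let $\nu'$ be the contribution of $\Sigma_0$.

By (S2), $\Sigma_0$ is covered by $N^C$ charts with bounded first derivatives. In each chart $dE=\nabla E\cdot d\xi$. So the energies occurring in $\Sigma_0$ lie in $N^C$ intervals of length $C\beta$.

Fix one of these intervals and a point $E'\in\mathcal I'$ in it. Let $\xi\notin X_j(E')$, and let $\psi$ be a unit eigenvector of $h_N(\xi)$ whose eigenvalue $E$ lies in the interval. By \eqref{row} at scale $n$,
\[
|\psi(0)|=\Bigl|(E-E')\sum g\psi-\sum r\psi\Bigr|\le C\beta e^{2n^a}+e^{-\rho n/10}\le2e^{-\rho n/10}.
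\]
The same bound follows for $|\Pi_E(\xi)(0,k)|$. On $Q\cap X_j(E')$, which has measure at most $e^{-n^{c_1}}$, we use $\sum_E|\Pi_E(\xi)(0,k)|\le1$. Since $N\le n^C$, we get
\[
\|\nu'\|\le N^C\bigl(e^{-\rho n/10}+e^{-n^{c_1}}\bigr)\le e^{-n^{c_1}/2}.
\]

Now let $l\ge1$, and fix all coordinates of $\xi$ except $\xi_l$. By (S1), the slice of $\Sigma_l$ splits into at most $N^C$ points and arcs with two properties. On each arc $E$ is a strictly monotone function of $\xi_l$. The real and imaginary parts of $\Pi_E(\xi)(0,k)/|\partial_lE|$ are monotone along each arc.

Change variables from $\xi_l$ to $E$. Each arc contributes a density bounded by $1/\beta$, with total variation at most $C/\beta$ on $\R$. Summing over the arcs and integrating in the other coordinates, we obtain a density $p$ with $\|p\|_{L^1}\le1$ and $\|p(\cdot+t)-p\|_{L^1}\le N^C\beta^{-1}|t|$.
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{thm1} and \ref{thm2}]
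Put $\eta_j=e^{-N_j}$. For large $j$ let $n=N_j$, $N=N_{j+2}$ and
\[
w(x)=\frac1{x-i\eta_j}-\frac1{x-i\eta_{j+1}} .
\]
Then $|w(x)|\le\eta_j|x-i\eta_j|^{-1}|x-i\eta_{j+1}|^{-1}$. In particular $|w(x)|\le\eta_j$ for $|x|\ge1$, and
\[
\int w=0,\qquad\int|w|\le CN,\qquad\int|w(x)|\min(|x|,1)\,dx\le Cne^{-n}.
\]
Split each $\nu_k$ into $p\,dE$, $\nu'$ and the part outside $\mathcal I'$. For the first piece use $\int w=0$ and Lemma \ref{bv}. We find
\[
\|\cM_N(\cdot+i\eta_j)-\cM_N(\cdot+i\eta_{j+1})\|_{L^1(\mathcal I)}\le CN^b\bigl(ne^{-n/3}+Ne^{-n^{c_1}/2}+e^{-n}\bigr).
\]
Since $N^{c_1}\ge N_{j+1}^2$, Lemma \ref{approx} lets us replace $\cM_N$ by $\cM$ on both lines, with an error at most $Ce^{-N_{j+1}}$. Hence
\[
\|\cM(\cdot+i\eta_j)-\cM(\cdot+i\eta_{j+1})\|_{L^1(\mathcal I)}\le e^{-N_j^{c_1}/3}
\]
for all large $j$.

Thus $\pi^{-1}\im\cM(\cdot+i\eta_j)$ converges in $L^1(\mathcal I)$. It also converges weakly to $\mu_f$. So $\mu_f$ is absolutely continuous in the interior of $\mathcal I$. Letting $E_*$ range over $\R$, respectively over $[E_0,\infty)$, and undoing the scaling gives both theorems.
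\end{proof}

\appendix
\section{}

The first lemma is the interpolation determinant argument of \cite{BP89,PW06}, for points near a set rather than on it.

\begin{lem}\label{interp}
Let $m\ge1$ and $\epsilon>0$. There are $t,A_1,C$ such that the following holds for large $N$. Let $Z\subset[-2N,2N]^m$ be semi-algebraic of dimension less than $m$ and of complexity $B$. Then the integer points within distance $N^{-A_1}$ of $Z$ lie on the zero sets of at most $CB^CN^\epsilon$ nonzero integer polynomials of degree at most $t$, with coefficients at most $N^C$.
\end{lem}

\begin{proof}
If $m=1$, then $Z$ has at most $B^C$ points and linear polynomials suffice. Let $m\ge2$, and let $\ell=\binom{t+m}m$ be the number of monomials $x^\alpha$ of degree at most $t$. Parametrize $Z/(2N)$ by (S2) with $r=\ell$. Cut the domain of each chart $\varphi$ into $O(N^\epsilon)$ cubes of side $s=N^{-\epsilon/(m-1)}$.

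Take $y_1,\dots,y_\ell$ in one cube. In $\det(\varphi(y_i)^\alpha)_{\alpha,i}$, expand each column by Taylor's formula with a remainder of order $\ell$. A term vanishes if two columns use the same Taylor coefficient. Any $\ell$ distinct multi-indices in $m-1$ variables have total degree at least $c\ell^{m/(m-1)}$, with $c=c(m)$. A remainder has at least the order of any of the first $\ell$ multi-indices. So the determinant is $O(s^{c\ell^{m/(m-1)}})$.

If $k_i$ are integer points within $N^{-A_1}$ of $2N\varphi(y_i)$, it follows that
\[
|\det(k_i^\alpha)|\le C(2N)^{t\ell}\bigl(s^{c\ell^{m/(m-1)}}+N^{-A_1}\bigr).
\]
Since $\ell^{1/(m-1)}\ge ct^{m/(m-1)}$, the right side is less than $1$ if $t$ is large and $A_1=t\ell+1$. So this integer determinant is zero. The matrix of monomials at all the integer points attached to the cube therefore has rank less than $\ell$. Cramer's rule gives the polynomial.
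\end{proof}

\begin{lem}\label{quad}
Let $S\subset\C^b$ be an irreducible surface of degree $2$ defined over $\Q$. Then $S\cap\Lambda_L$ has $O(L^{1+\epsilon})$ points that lie on no real line contained in $S$. The constant depends only on $b$ and $\epsilon$.
\end{lem}

\begin{proof}
The surface spans a rational affine $3$-space. Projecting that space bijectively onto three coordinates, we may assume $b=3$. If the quadratic part $q$ of the equation has rank $1$, then $S$ is a union of parallel real lines and there is nothing to count.

Otherwise the adjugate form of $q$ is nonzero, so it is nonzero at some $v\in\{0,1\}^3$. Then $q$ is nondegenerate on the plane $v\cdot x=0$. Cut $S$ by the $O(L)$ planes $v\cdot x=j$ that meet $\Lambda_L$. A section that is a pair of lines contributes at most one point.

Any other section is an irreducible central conic. If it contains five points of $\Lambda_L$, they determine it, so it has an integer equation with coefficients $O(L^C)$. Completing squares leads to $X^2-DY^2=t$, with nonzero integers $D,t$ and with $D,t,X,Y=O(L^C)$. This equation has $O(L^\epsilon)$ solutions \cite[Lemma 3.5]{VW95}.
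\end{proof}

\begin{lem}\label{cartan}
Let $D$ be holomorphic on $\{y\in\C^p:\|y\|<20r\}$, with $|D|\le e^{\mathcal T}$ and $\mathcal T\ge1$. Suppose that $|D(y_0)|\ge e^{-\mathcal T}$, where $y_0$ is a complex multiple of a real vector and $\|y_0\|\le r$. Then, with $C=C(p)$,
\[
\mes\{y\in\R^p:\ \|y\|\le r,\ |D(y)|\le e^{-t\mathcal T}\}\le Cr^pe^{-t/C}\qquad(t\ge1).
\]
\end{lem}

\begin{proof}
For $p=1$ this is Cartan's estimate \cite[Lecture 11]{Lev}. Applied on the complex line through $0$ and $y_0$, it gives a real point $y_1$ with $\|y_1\|\le r$ and $|D(y_1)|\ge e^{-C\mathcal T}$. Apply it again on every real line through $y_1$, and integrate in polar coordinates centred at $y_1$.
\end{proof}

\end{document}
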